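\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\RR}{\mathcal{L}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\jet}{\mathrm{jet}}

\title{Explicit Codes with Optimal Rate and List Size over\\ Polynomial Alphabets in the High-Noise Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit list decodable codes whose alphabet size is optimal up to a constant factor in the exponent. Construction, encoding and decoding all take deterministic polynomial time.
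\begin{itemize}
\item \textbf{High Noise:} For every $\eps>0$ we obtain codes of rate $\eps/2$ over an alphabet of size $\poly(1/\eps)$ that are list decodable from a $1-\eps$ fraction of errors with list size $O(1/\eps)$. The explicit codes of Li and Mao with rate $\Omega(\eps)$ have a quasi-polynomial alphabet and a list size that grows with the block length.
\item \textbf{All Rates:} For every rate $R$ and gap $\delta$ we obtain codes that are list decodable from a $1-R-\delta$ fraction of errors, with alphabet size $2^{O(1/\delta)}$ and list size $O(1/\delta^2)$. For list recovery with input lists of size $\ell$, these bounds become $(2\ell)^{O(1/\delta)}$ and $O(\ell/\delta^2)$.
\end{itemize}
The codes are nonlinear subcodes of algebraic geometry codes. Building on the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng, we show that any $O(\ell/\delta)$ members of a list satisfy one fixed differential equation, which depends on neither the received word nor the block length. A polynomial map of constant size then removes every long list from the code.
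\end{abstract}

\section{Introduction}

A code of block length $n$ is a set $\mathcal C\subseteq\Sigma^n$, and its rate is $\log_{|\Sigma|}|\mathcal C|/n$. It is \emph{$(\rho,L)$-list decodable} if every Hamming ball of radius $\rho n$ contains at most $L$ codewords. It is \emph{$(\rho,\ell,L)$-list recoverable} if, for all input lists $S_1,\dots,S_n\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords satisfy $c_i\in S_i$ for at least $(1-\rho)n$ indices $i$. List decoding is the case $\ell=1$.

Write $a=1-\rho$ for the agreement. A random code of rate $a-\delta$ over an alphabet of size $(4\ell/a)^{O(a/\delta)}$ is list recoverable with $L=O(\ell/\delta)$. The challenge is to match these parameters with an explicit code that can be decoded efficiently.

\paragraph{List Decoding from High Noise.}
When $\rho=1-\eps$, the target is rate $\Omega(\eps)$, alphabet size $\poly(1/\eps)$ and list size $O(1/\eps)$. Guruswami and Indyk \cite{GI01} reached this list size at rate $\Omega(\eps^2)$. Guruswami \cite{Gur04} came within a polylogarithmic factor of the rate, with subexponential lists. Both alphabets are exponential in $1/\eps$.

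Li and Mao \cite{LM24} reduced the alphabet to $\exp(\poly\log(1/\eps))$. Their explicit codes have either rate $\Omega(\eps)$ and list size $\exp\exp\exp(\log^*n)$, or rate $\Omega(\eps^2)$ and list size $O(1/\eps)$. They also gave a randomized construction over a polynomial alphabet that misses both the rate and the list size by a factor $\log^2(1/\eps)$. They asked whether these factors and the randomness can be removed, and whether capacity can be reached at other rates.

\paragraph{Codes at Capacity.}
Folded Reed--Solomon codes reach capacity \cite{GR08} with list size $O(1/\delta)$ \cite{CZ25}, but their alphabet grows with $n$. Subcodes of algebraic geometry codes reach capacity with alphabet size $\exp(\tilde O(1/\delta^2))$ \cite{GX22} and list size $\exp(\poly(1/\delta))$ \cite{GRZ22}. Expander-based codes have list size $O(1/\delta)$ over a doubly exponential alphabet \cite{JMST25,GGH26}, and some admit near-linear time decoders \cite{ST25}. Liu \cite{Liu26} builds subspace design codes whose alphabet is singly exponential in the dimension of the subspaces. In the high-noise regime, all of these alphabets are at least exponential in $1/\eps$.

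For list recovery, additive codes need output lists of size $\ell^{\Omega(R/\delta)}$ \cite{LS25}, and so do the usual expander-based constructions \cite{BCPZ26}. Brakensiek et al.\ \cite{BCC26} recently obtained lists of size $\poly(\ell,1/\delta)$ from explicit subspace evasive subcodes of folded Reed--Solomon codes.

\paragraph{Hidden Derivatives.}
Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCP26} showed that ordinary Reed--Solomon codes over prime fields can be decoded up to capacity; see also \cite{Jer26,HKS26}. Their decoder interpolates a differential equation for the message, although it receives no derivative. The alphabet has size at least $n$, and the list size is $n^{O_\delta(1)}$.

\subsection{Our Results}

We call a family of codes \emph{explicit} if it has infinitely many block lengths $n$ and, for fixed parameters, each code can be constructed and encoded deterministically in time $\poly(n)$. Our first theorem meets all three targets in the high-noise regime.

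\begin{theorem}\label{thm:high}
For every $\eps\in(0,1)$ there is an explicit family of codes of rate at least $\eps/2$ and relative distance at least $1-\eps$ over an alphabet of size $(4/\eps)^{O(1)}$. A code of length $n$ in the family can be list decoded from a $1-\eps$ fraction of errors, with list size at most $440/\eps$, in deterministic time $O_\eps(n^{O(1)})$.
\end{theorem}

The rate and the list size are optimal up to constant factors, and at this rate the alphabet must have size at least $\eps^{-2}$ (Proposition~\ref{prop:lower}). Theorem~\ref{thm:high} improves the three list decoding theorems of \cite{LM24} (Theorems 1.3, 1.4 and 1.6) with a single code. It provides the codes that Li and Mao hoped to get from explicit multi-set dispersers, although it does not construct those graphs. Table~\ref{tab} gives a comparison.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
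\begin{tabular}{|c|c|c|c|c|}
\hline
 & \textbf{Rate} & \textbf{Alphabet size} & \textbf{List size} & \textbf{Construction}\\\hline
\cite{GI01} & $\eps^2$ & $\exp(\tilde O(1/\eps))$ & $1/\eps$ & D\\\hline
\cite{GRZ22} & $\eps$ & $\exp(\tilde O(1/\eps^2))$ & $\exp(\poly(1/\eps))$ & D\\\hline
\cite{CZ25} & $\eps$ & $\poly_\eps(n)$ & $1/\eps$ & D\\\hline
\cite{JMST25,GGH26} & $\eps$ & $\exp\exp(\poly(1/\eps))$ & $1/\eps$ & D\\\hline
\cite{LM24} & $\eps$ & $\exp(\poly\log(1/\eps))$ & $\exp\exp\exp(\log^*n)$ & D\\\hline
\cite{LM24} & $\eps^2$ & $\exp(\poly\log(1/\eps))$ & $1/\eps$ & D\\\hline
\cite{LM24} & $\eps/\log^2(1/\eps)$ & $\poly(1/\eps)$ & $\log^2(1/\eps)/\eps$ & P\\\hline
Theorem~\ref{thm:high} & $\eps$ & $\poly(1/\eps)$ & $1/\eps$ & D\\\hline
\end{tabular}
\caption{List decoding from a $1-\eps$ fraction of errors, with constant factors suppressed. The construction is deterministic (D) or probabilistic (P).}
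\label{tab}
\end{table}

Theorem~\ref{thm:high} is the case $\ell=1$, $a=\eps$, $\delta=\eps/2$ of our main theorem.

\begin{theorem}\label{thm:main}
For every integer $\ell\ge1$ and all $0<\delta<a\le1$ there is an explicit family of codes of rate at least $a-\delta$ and relative distance at least $1-a$ that are $(1-a,\ell,L)$-list recoverable, where
\[
|\Sigma|\le(4\ell/a)^{O(a/\delta)}\qquad\text{and}\qquad L\le 110\,\ell a/\delta^2 .
\]
The list can be computed in deterministic time $O_{\ell,a,\delta}(n^{O(1)})$. The constants in both exponents are absolute.
\end{theorem}

\begin{corollary}\label{cor:cap}
For all $R,\delta>0$ with $R+\delta\le 1$ there is an explicit family of codes of rate at least $R$, over an alphabet of size $2^{O(1/\delta)}$, that can be list decoded in polynomial time from a $1-R-\delta$ fraction of errors with list size $O(1/\delta^2)$.
\end{corollary}

The alphabet size in Theorem~\ref{thm:main} is optimal up to the constant in the exponent whenever $\ell/a$ is bounded away from $1$. We know of no earlier explicit capacity-achieving code with this property.

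Two limitations remain. First, the lower bound on the list size is $(\ell-a)/\delta$ \cite{BCPZ26}. We match its order when $\delta=\Omega(a)$, but in general we lose a factor $a/\delta$. Second, our codes are nonlinear and our algorithms take polynomial time with a very large constant factor. In particular, we do not supersede the linear-time unique decoder of \cite{LM24}.

\subsection{Proof Overview}

\paragraph{The Code.}
We start from an algebraic geometry code on the Garcia--Stichtenoth curve over $\F_{p^2}$, where $p$ is a large constant prime. We fix a point of the curve whose field of definition has degree $\Theta(n)$. The first $s$ Taylor coefficients of a function at that point form its \emph{jet}. Here $s$ is a constant, yet the jet carries almost all the information in the function. Our messages are the jets on the graph of a fixed polynomial map $\psi$.

Reduction at a place of large degree comes from \cite{PV05,GP08}. Shrinking lists by passing to an evasive subcode comes from \cite{Gur11,DL12,DKL14,GX22}. Our choice of $\psi$ is a version of the random algebraic method \cite{Buk15,SuT23}.

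\paragraph{One Equation for All Lists.}
In \cite{BCP26}, the interpolated equation depends on the received word. Our main new step is to interpolate an equation in $r=O(\ell/\delta)$ unknown functions that has \emph{constant coefficients}. We require it to vanish to high order wherever many of the functions collide. The number of collision patterns is bounded, so one equation handles all of them, at every point of the curve. Any $r$ members of any list then satisfy it. The idea resembles the jet differentials of Green and Griffiths \cite{GG80}.

\paragraph{Bounding the List.}
The equation determines one of any $r$ functions from the others, up to a few initial values. Hence the jets of $L$ members of a list lie on a fixed variety of dimension about $rs$. Requiring the jets to lie on the graph of $\psi$ imposes about $(\delta/a)s$ conditions on each of them. For $L\gg ra/\delta$, a generic $\psi$ leaves no solution. The variety does not depend on $n$, so one $\psi$ works for all block lengths.

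\paragraph{Decoding.}
The decoder runs the interpolation of \cite{BCP26} on the curve. In characteristic $p$ the resulting equation can have exponentially many solutions. Their jets, however, lie on a few varieties of small dimension and bounded degree, and each of these meets the graph of $\psi$ in boundedly many points. Our treatment of the differential equation follows Kopparty \cite{Kop15}. Varieties of solutions also appear in \cite{Jer26}.

\subsection*{Outline of the Paper}
Section~\ref{sec:pre} fixes the parameters and the curve. Section~\ref{sec:code} defines the code, and Section~\ref{sec:int} constructs the two differential equations. Section~\ref{sec:list} bounds the list size. Section~\ref{sec:alg} gives the decoder and proves Theorem~\ref{thm:main}. Section~\ref{sec:open} lists open problems.

\section{Preliminary}\label{sec:pre}

We fix $\ell,a,\delta$, and write $O_*(\cdot)$ for bounds whose constant depends only on them. We use standard facts on function fields \cite{Sti09} and on the dimension of constructible sets. We first record the usual volume bound.

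\begin{proposition}\label{prop:lower}
If a family of $q$-ary codes of rate at least $a-\delta>0$ is $(1-a,\ell,2^{o(n)})$-list recoverable, then $q\ge(\ell/a)^{a/\delta}$.
\end{proposition}
\begin{proof}
Choose the input lists independently at random, and put $\theta=\min(1,\ell/q)$. A given codeword has at least $an$ agreements with probability at least $2^{-o(n)}\min(1,\theta/a)^{an}$. The expected list size must be $2^{o(n)}$, so $\theta<a$ and $q^{a-\delta}(\ell/(qa))^a\le1$.
\end{proof}

\paragraph{Parameters.}
Put $\gamma=\delta/a$ and $\Lambda=\ln(4\ell/a)$. Define
\begin{gather*}
B=\lceil \exp(100\Lambda/\gamma)\rceil,\qquad z=1-1/B,\qquad \lambda=-\ln z,\\
m=\lfloor\lambda^{-1}\ln(aB/\ell)\rfloor,\qquad D_1=\lceil\lambda^{-1}\ln(2B/a)\rceil,\qquad D=D_1+B,\\
r=\lceil10\ell/\delta\rceil,\qquad W=2B(rD_1+1),\qquad b=\lceil4/\gamma\rceil,\\
s=2b(W+2),\qquad t=s-2(W+2),\qquad L=2br.
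\end{gather*}
Let $p$ be the least prime with $p-1\ge100W/\delta$. Put $q=p^2$, and let $\K$ be the algebraic closure of $\F_p$. The alphabet will be $\F_q$.

\begin{lemma}\label{lem:par}
These parameters satisfy the following.
\begin{enumerate}
\item[(a)] $z^{-m}\le aB/\ell$ and $Bz^{D_1}\le a/2$.
\item[(b)] $B\le\gamma m/98$ and $(1-\gamma/2)D\le(1-0.47\gamma)m$.
\item[(c)] $(aB/\ell)^{2\ell}>2B\,r^{2\ell}\exp(2ar)$.
\item[(d)] $p>\max\{s,W,D,rm\}$, $\ q\le B^5$, and $L\le110\,\ell a/\delta^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. Note that $\Lambda>1.38$, $B\ge4^{100}$ and $B-1\le1/\lambda\le B$.

For (b), we have $m\ge(B-1)\cdot99\Lambda/\gamma-1\ge98\Lambda B/\gamma$. Also $D-m\le B+2+B\ln(2\ell/a^2)\le2\Lambda B$. Hence $D\le(1+\gamma/49)m$, and (b) follows.

For (c), we have $r\le11\ell/(a\gamma)$, so $\ln r\le2\Lambda/\gamma$ and $r\le B^{0.02}$. Also $\exp(2ar)\le\exp(22\ell/\gamma)\le B^{0.22\ell}$ and $aB/\ell\ge B^{0.99}$. It remains to note that $B^{1.98\ell}>2B^{1+0.26\ell}$.

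For (d), we have $D\le W$, $rm\le W$ and $b\le5/\gamma$. The last bound gives $s\le20W/\delta$ and the bound on $L$. Finally, $D_1\le B^{1.1}$, $W\le B^{2.2}$ and $1/\delta\le r$, so Bertrand's postulate gives $p\le B^{2.5}$.
\end{proof}

\paragraph{The Curve.}
For $h\ge1$, let $F=\F_q(x_1,\dots,x_h)$, where
\begin{equation}\label{eq:tower}
x_{i+1}^p+x_{i+1}=\frac{x_i^{p+1}}{x_i^p+x_i}\qquad(1\le i<h).
\end{equation}
For a divisor $G$, we write $\RR(G)$ for its Riemann--Roch space.

\begin{theorem}[\cite{GS96,SAK01}]
The field $F$ has degree $p^{h-1}$ over $\F_q(x_1)$, constant field $\F_q$, and genus $g\le p^h$. The pole of $x_1$ is totally ramified; call the place above it $P_\infty$. A basis of $\RR(kP_\infty)$, expressed in $x_1,\dots,x_h$, can be computed deterministically in time polynomial in $k$ and $p^h$.
\end{theorem}

A \emph{regular point} is a solution $\alpha\in\K^h$ of \eqref{eq:tower} with $\alpha_1^p+\alpha_1\ne0$. By induction, $\alpha_i^p+\alpha_i\neq0$ for all $i$. Hensel lifting gives an embedding $F\to\F_q(\alpha)((T))$ with $x_1\mapsto\alpha_1+T$ and $x_i\mapsto\alpha_i+O(T)$. We call the image of a function its \emph{expansion} at $\alpha$. The embedding defines a place of degree $[\F_q(\alpha):\F_q]$ that is unramified over $\F_q(x_1)$, and it turns $d/dx_1$ into $d/dT$.

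The map $y\mapsto y^p+y$ is the trace from $\F_q$ onto $\F_p$. Therefore exactly
\[
n=(p-1)p^h
\]
regular points lie in $\F_q^h$. These are the \emph{evaluation points}. For $j<p$, write $f^{[j]}=\frac1{j!}(d/dx_1)^jf$, and use the same notation for power series in $T$.

\begin{lemma}\label{lem:poles}
There is an effective divisor $E$, containing no regular point, such that $f^{[j]}\in\RR(kP_\infty+jE)$ for all $k\ge0$, $f\in\RR(kP_\infty)$ and $j<p$. Moreover,
\begin{equation}\label{eq:small}
W\deg E+3g+2\le\delta n/20.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the set of zeros and poles of $x_1^p+x_1$ in $F$. The different $\mathrm{Diff}$ of $F/\F_q(x_1)$ is supported on $\mathcal B$. Put $E=\mathrm{Diff}+\sum_{P\in\mathcal B}P$.

The divisor of $dx_1$ is $\mathrm{Diff}-2(x_1)_\infty$. Thus differentiation lowers the valuation at $P\in\mathcal B$ by at most the coefficient of $P$ in $E$, and it creates no pole outside $\mathcal B$. By the Hurwitz formula, $\deg E\le(2g-2+2p^{h-1})+(p+1)p^{h-1}\le4p^h$. The left side of \eqref{eq:small} is therefore at most $5Wp^h=5Wn/(p-1)\le\delta n/20$.
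\end{proof}

\paragraph{Differential Polynomials.}
We use variables $Y_{i,j}$ with $i\in[\nu]$ and $j\ge0$, and omit $i$ when $\nu=1$. The \emph{order} of $Y_{i,j}$ is $j$. The \emph{weight} of a monomial is the sum of the orders of its factors, counted with multiplicity. For a polynomial $G$ and a tuple $f=(f_1,\dots,f_\nu)$, we obtain $G(f)$ by substituting $f_i^{[j]}$ for $Y_{i,j}$.

For $f\in\K[[T]]$ and $\mu\le p$, we have the backward Taylor formula
\begin{equation}\label{eq:taylor}
f\equiv f(0)-\sum_{1\le j<\mu}(-T)^jf^{[j]}\pmod{T^\mu},
\end{equation}
as one checks on monomials. Let $\mathcal D$ be the derivation that acts as $d/dT$ on coefficients and sends $Y_{i,j}$ to $(j+1)Y_{i,j+1}$. Then $(\mathcal DG)(f)=\frac d{dT}G(f)$. Below, a polynomial counts as one of its own iterated partial derivatives.

\begin{lemma}\label{lem:sep}
Let $G_0\neq0$ be a polynomial over $\K((T))$ in variables of order at most $W$, with degree less than $p$ in each variable. Suppose that $f\in\K[[T]]^\nu$ and $G_0(f)=0$. Then there are an iterated partial derivative $G$ of $G_0$ and a variable $Y_{i,o}$ of the largest order occurring in $G$ such that
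\[
G(f)=0\quad\text{and}\quad G'(f)\ne0,\qquad\text{where }G'=\partial G/\partial Y_{i,o}.
\]
Moreover, for $1\le c<s-o$,
\begin{equation}\label{eq:sep}
\mathcal D^cG=\tfrac{(o+c)!}{o!}\,G'\,Y_{i,o+c}+G_c,
\end{equation}
where $G_c$ involves only variables of order at most $o+c$ and does not involve $Y_{i,o+c}$.
\end{lemma}
\begin{proof}
Among the nonzero iterated partial derivatives that vanish at $f$, choose $G$ of least total degree. It is not constant, so it contains a variable $Y_{i,o}$ of largest order. Since the degrees are less than $p$, we have $G'\ne0$. By minimality, $G'(f)\neq0$. Formula \eqref{eq:sep} follows from the chain rule by induction on $c$. Its numerical factor is nonzero because $s<p$.
\end{proof}

\section{Jet-Constrained Code}\label{sec:code}

We need a regular point whose degree is a prescribed fraction of $n$. The next lemma finds one without randomness.

\begin{lemma}\label{lem:point}
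Given $d_0\ge2$ and $j\ge1$, one can find a level $h$ with $j+1\le h\le2j+1$ and a regular point $\alpha\in\K^h$ whose degree $d$ is a multiple of $d_0$ and satisfies
\[
\frac dn=\frac{d_0}{(p-1)p^{j+1}}.
\]
The algorithm is deterministic and takes time polynomial in $d_0$ and $p^j$.
\end{lemma}
\begin{proof}
Choose $\alpha_1$ of degree $d_0$ over $\F_q$ \cite{Sho90}. Then $\alpha_1^p+\alpha_1\ne0$, since all roots of $Y^p+Y$ lie in $\F_q$. We solve \eqref{eq:tower} one step at a time. Each step solves $Y^p+Y=\beta$ for a nonzero $\beta$ in the current field $k_0$.

Fix $\omega\in\F_q$ with $\omega^{p-1}=-1$. The substitution $Y=\omega U$ gives $U^p-U=-\beta/\omega$. If $\mathrm{Tr}_{k_0/\F_p}(\beta/\omega)=0$, there is a root in $k_0$, which linear algebra finds, and we call the step \emph{split}. Otherwise the polynomial is irreducible, we adjoin a root $y$, and the degree is multiplied by $p$.

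A step that is not split is always followed by a split step. Indeed, the conjugates of $y$ over $k_0$ are $y+c\omega$ with $c\in\F_p$, and the next right-hand side is $y^{p+1}/\beta$. Since $p>3$,
\[
\mathrm{Tr}_{k_0(y)/k_0}(y^{p+1})=\sum_{c\in\F_p}(y^p-c\omega)(y+c\omega)=0 .
\]
Hence $y^{p+1}/(\beta\omega)$ has absolute trace zero.

We stop after the $j$-th split step. Then $j\le h-1\le2j$ and $d=d_0p^{h-1-j}$.
\end{proof}

Let $\psi:\K^t\to\K^{s-t}$ be a polynomial map with coefficients in a finite field $\F_{q^{d_*}}$. We choose $\psi$ later, independently of $n$. For each large $j$, apply Lemma~\ref{lem:point}, taking $d_0$ to be the largest multiple of $d_*$ that is at most $(a-0.6\delta)(p-1)p^{j+1}/s$. When $j$ is large enough, this gives
\begin{equation}\label{eq:sd}
(a-0.7\delta)n\le sd\le(a-0.6\delta)n .
\end{equation}
Put $k=\lfloor(1-\gamma/2)an\rfloor$. For $f\in\K[[T]]$, let $\jet(f)\in\K^s$ be the vector of its first $s$ coefficients. Expansion at $\alpha$ then defines an $\F_q$-linear map
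\[
\jet:\RR(kP_\infty)\to\F_{q^d}^{\,s}.
\]
Its kernel is $\RR(kP_\infty-s\mathfrak P)$, where $\mathfrak P$ is the place of $\alpha$. By \eqref{eq:small} and \eqref{eq:sd} we have $k-sd\ge2g-1$, so the map is onto by the Riemann--Roch theorem. Fix a linear right inverse.

\begin{definition}
For a message $u\in\F_{q^d}^{\,t}$, let $f_u\in\RR(kP_\infty)$ be the image of $(u,\psi(u))$ under this right inverse. The codeword of $u$ lists the values of $f_u$ at the $n$ evaluation points. We denote the resulting code by $\mathcal C_\psi$.
\end{definition}

Distinct messages give distinct functions, so $\mathcal C_\psi$ has distance at least $n-k\ge(1-a)n$. Its rate is
\[
\frac{td}n=\Bigl(1-\frac1b\Bigr)\frac{sd}{n}\ge\Bigl(1-\frac\gamma4\Bigr)(a-0.7\delta)\ge a-\delta .
\]
Given $\psi$, construction and encoding take time $O_*(n^{O(1)})$.

\begin{definition}
The map $\psi$ \emph{avoids} a set $\mathcal V\subseteq(\K^s)^N$ if there are no pairwise distinct $u_1,\dots,u_N\in\K^t$ with $\bigl((u_i,\psi(u_i))\bigr)_{i\in[N]}\in\mathcal V$.
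\end{definition}

\begin{lemma}\label{lem:avoid}
Given finitely many constructible sets $\mathcal V\subseteq(\K^s)^{N}$, each with its own $N$ and with $\dim\mathcal V<N(s-t)$, there is a polynomial map $\psi$ over a finite field that avoids all of them. It can be found by a finite computation from formulas defining the sets.
\end{lemma}
\begin{proof}
Let $\Psi$ be the vector space of polynomial maps $\K^t\to\K^{s-t}$ whose degree is at most the largest $N$. Fix one of the sets $\mathcal V$. Consider the pairs $\bigl(\psi,(u_i,v_i)_{i\in[N]}\bigr)\in\Psi\times\mathcal V$ in which the $u_i$ are distinct and $\psi(u_i)=v_i$ for all $i$.

By polynomial interpolation, every nonempty fiber over $\mathcal V$ is an affine subspace of $\Psi$ of codimension $N(s-t)$. The set of pairs therefore has dimension at most $\dim\mathcal V+\dim\Psi-N(s-t)<\dim\Psi$. So does its projection to $\Psi$. Finitely many such projections cannot cover $\Psi$.

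Every element of $\Psi$ is defined over a finite field. To find a good one, enumerate $\Psi$ and test each candidate by quantifier elimination over $\K$.
\end{proof}

\section{Interpolation with Hidden Derivatives}\label{sec:int}

Fix input lists $S_P\subseteq\F_q$ of size at most $\ell$, one for each evaluation point $P$. Call $f\in\RR(kP_\infty)$ \emph{close} to the lists if $f(P)\in S_P$ for at least $an$ points $P$. We construct two differential equations for close functions. Both rest on one counting lemma.

A monomial in the variables $Y_{i,j}$, $i\in[\nu]$, is \emph{admissible} if, for each $i$, it has degree less than $B$ in $Y_{i,0}$ and total degree at most $D_1$ in $Y_{i,1},Y_{i,2},\dots$. Let $M_\nu(w)$ be the number of admissible monomials of weight at most $w$. Let $N_\nu(w)$ be the number of all monomials of weight at most $w$ in the variables of positive order. By Lemma~\ref{lem:poles}, an admissible monomial of weight at most $W$, evaluated at functions in $\RR(kP_\infty)$, lies in
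\begin{equation}\label{eq:poles}
\RR(\nu DkP_\infty+WE).
\end{equation}

\begin{lemma}\label{lem:count}
Let $1\le\nu\le r$, and let $\kappa_0,\kappa_1,\dots$ be finitely many nonnegative reals with $\sum_c\kappa_cz^{-c}<\frac12B^\nu\exp(-a\nu)$. Then some $w\le W$ satisfies $M_\nu(w)>\sum_c\kappa_cN_\nu(w+c)$.
\end{lemma}
\begin{proof}
Put $Z=\prod_{j\ge1}(1-z^j)^{-1}$ and $Z_1=\prod_{j=1}^{D_1}(1-z^j)^{-1}$. These are the generating functions of all partitions and of partitions with at most $D_1$ parts. Since $1/(1-z)=B$,
\[
\sum_{w\ge0}M_\nu(w)z^w=B(BZ_1)^\nu,\qquad\sum_{w\ge0}N_\nu(w+c)z^w\le z^{-c}BZ^\nu .
\]
By Lemma~\ref{lem:par}(a), $Z_1/Z\ge1-\sum_{j>D_1}z^j\ge1-a/2\ge\exp(-a)$.

The distribution on $w$ that is proportional to $M_\nu(w)z^w$ has mean
\[
\frac z{1-z}+\nu\sum_{j=1}^{D_1}\frac{jz^j}{1-z^j}\le B(1+\nu D_1)\le\frac W2,
\]
where we used $1-z^j\ge(1-z)jz^{j-1}$. Markov's inequality now gives
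\[
\sum_{w\le W}M_\nu(w)z^w\ge\tfrac12B^{\nu+1}Z^\nu\exp(-a\nu)>BZ^\nu\sum_c\kappa_cz^{-c}\ge\sum_{w\le W}z^w\sum_c\kappa_cN_\nu(w+c).\qedhere
\]
\end{proof}

We will also use the bound $\sum_{c<\mu}z^{-c}\le Bz^{-\mu}$.

\subsection*{The Universal Equation}

\begin{theorem}\label{thm:univ}
There is a nonzero polynomial $Q_0$ over $\F_p$ in the variables $Y_{i,j}$, $i\in[r]$, $j\le W$, that has degree at most $D$ in each variable and depends only on $\ell,a,\delta$, with the following property. If $f_1,\dots,f_r$ are close to the same input lists, then $Q_0(f_1,\dots,f_r)=0$.
\end{theorem}
\begin{proof}
A \emph{pattern} is a set $I\subseteq[r]$ of size $\sigma>2\ell$, together with a map $\pi:I\to[r]\setminus I$ that takes at most $\ell$ values. There are at most $\binom r\sigma r^\ell\ell^\sigma$ patterns of size $\sigma$. Put $m_\sigma=(\sigma-2\ell)m$, which is less than $p$.

We look for $Q_0$ in the span of the admissible monomials of weight at most $w$. For every pattern, we require that $Q_0$ become divisible by $T^{m_\sigma}$, as a polynomial in $T$ and the $Y_{i,j}$, under the substitution
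\begin{equation}\label{eq:sub}
Y_{i,0}\mapsto Y_{\pi(i),0}-\sum_{1\le j<m_\sigma}(-T)^j\bigl(Y_{i,j}-Y_{\pi(i),j}\bigr)\qquad(i\in I).
\end{equation}

After the substitution, the coefficient of $T^c$ has weight at most $w+c$, and it does not involve $Y_{i,0}$ for $i\in I$. It has degree less than $rB$ in $Y_{i,0}$ for the at most $\ell$ indices $i\in\pi(I)$, and degree less than $B$ in the other variables of order zero. Its vanishing is therefore a system of at most $r^\ell B^{r-\sigma}N_r(w+c)$ homogeneous linear equations over $\F_p$.

Let $\kappa_c$ be the sum of $r^\ell B^{r-\sigma}$ over all patterns with $m_\sigma>c$. By Lemma~\ref{lem:par}(a) and (c),
\begin{align*}
\sum_c\kappa_cz^{-c}
&\le\sum_\sigma\binom r\sigma r^{2\ell}\ell^\sigma B^{r-\sigma}\cdot B\Bigl(\frac{aB}\ell\Bigr)^{\sigma-2\ell}\\
&\le B^{r+1}r^{2\ell}\Bigl(\frac{aB}\ell\Bigr)^{-2\ell}(1+a)^r<\tfrac12B^r\exp(-ar).
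\end{align*}
By Lemma~\ref{lem:count}, for some $w\le W$ there are more unknowns than equations. Let $Q_0$ be a nonzero solution. The linear system involves neither the curve nor the input lists.

Now let $f_1,\dots,f_r$ be close to the lists. At an evaluation point $P$, let $c_P$ be the number of indices $i$ with $f_i(P)\in S_P$. Group these indices by the value $f_i(P)$, and choose a representative in each of the at most $\ell$ groups. Let $I$ consist of the other indices in the groups, and let $\pi$ send each of them to its representative. Then $\sigma=|I|\ge c_P-\ell$.

If $\sigma>2\ell$, apply \eqref{eq:taylor} to the expansion of $f_i-f_{\pi(i)}$ at $P$. It shows that the two sides of \eqref{eq:sub} take the same value modulo $T^{m_\sigma}$. Hence $Q_0(f)$ vanishes at $P$ to order at least $m(c_P-3\ell)$. The same bound is trivial if $\sigma\le2\ell$.

Since $\sum_Pc_P\ge ran$ and $r\ge10\ell/\delta$, these orders add up to at least
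\[
mn(ra-3\ell)\ge(1-0.3\gamma)\,rman .
\]
By \eqref{eq:poles}, \eqref{eq:small} and Lemma~\ref{lem:par}(b), the pole divisor of $Q_0(f)$ has degree at most
\[
rDk+W\deg E\le(1-0.47\gamma+0.05\gamma)\,rman .
\]
This is less than the number of zeros, so $Q_0(f)=0$.
\end{proof}

\subsection*{The Equation for One Input}

The next result carries the interpolation step of \cite{BCP26} over to the curve. Put $k'=\lceil6aBn\rceil+g$.

\begin{theorem}\label{thm:one}
Given the input lists, one can compute in time $O_*(n^{O(1)})$ a nonzero polynomial $Q(Y_0,\dots,Y_W)$, of total degree at most $D$ and with coefficients in $\RR(k'P_\infty)$, such that $Q(f)=0$ for every close $f$.
\end{theorem}
\begin{proof}
Let $Q$ be a combination of the admissible monomials of weight at most $w$, with coefficients in $\RR(k'P_\infty)$. This space has dimension $A>6aBn$, so there are $AM_1(w)$ unknowns over $\F_q$.

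For every $P$ and every $y\in S_P$, expand the coefficients at $P$ and substitute
\[
Y_0\mapsto y-\sum_{1\le j<m}(-T)^jY_j .
\]
We require the result to be divisible by $T^m$. The coefficient of $T^c$ has weight at most $w+c$ and does not involve $Y_0$. In total there are at most $\ell n\sum_{c<m}N_1(w+c)$ homogeneous linear equations. Taking $\kappa_c=\ell n/A$ for $c<m$, we get
\[
\sum_c\kappa_cz^{-c}\le\frac{\ell n}A\cdot B\cdot\frac{aB}\ell<\frac B6<\tfrac12B\exp(-a).
\]
By Lemma~\ref{lem:count}, a nonzero solution exists for some $w\le W$. Gaussian elimination finds it.

If $f$ is close, then by \eqref{eq:taylor} the function $Q(f)$ has at least $man$ zeros, counted with multiplicity. By \eqref{eq:poles}, \eqref{eq:small} and Lemma~\ref{lem:par}(b), its pole divisor has degree at most
\[
Dk+6aBn+(1+g+W\deg E)\le(1-0.47\gamma+0.07\gamma+0.05\gamma)\,man<man .
\]
Hence $Q(f)=0$.
\end{proof}

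\section{Bounding the List Size}\label{sec:list}

We now turn the universal equation into a variety that $\psi$ can avoid.

\begin{theorem}\label{thm:list}
There is a closed set $\mathcal V_0\subseteq(\K^s)^L$ with $\dim\mathcal V_0<L(s-t)$, computable from $\ell,a,\delta$ alone, such that $\mathcal C_\psi$ is $(1-a,\ell,L-1)$-list recoverable whenever $\psi$ avoids $\mathcal V_0$.
\end{theorem}
\begin{proof}
Suppose that $f_1,\dots,f_L\in\K[[T]]$ satisfy
\begin{equation}\label{eq:all}
Q_0(f_{i_1},\dots,f_{i_r})=0\qquad\text{for all }i_1<\dots<i_r .
\end{equation}
Start with the index set $[L]$. While at least $r$ indices remain, apply Lemma~\ref{lem:sep} to $Q_0$ and the functions with the $r$ smallest remaining indices. The lemma gives a polynomial $G$ over $\F_p$ and a variable $Y_{i,o}$, which we write in terms of the original indices. Record this pair and remove $i$.

Call the sequence of recorded pairs a \emph{transcript}. Only finitely many transcripts are possible, and they can be listed from $Q_0$ and $L$.

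Give $(\K^s)^L$ the coordinates $Y_{i,j}$ with $i\in[L]$ and $j<s$. For a transcript $\tau$, let $X_\tau$ be the set of points that satisfy, for every recorded pair,
\[
G'\ne0\qquad\text{and}\qquad\mathcal D^cG=0\quad(1\le c<s-o).
\]
By \eqref{eq:sep}, these conditions determine $Y_{i,o+1},\dots,Y_{i,s-1}$ from $Y_{i,0},\dots,Y_{i,o}$ and the coordinates of the indices that remain after $i$ is removed.

Read the transcript backwards. A point of $X_\tau$ is then determined by all $s$ coordinates of the last $r-1$ indices, together with at most $W+1$ coordinates of each removed index. Since $rs=L(W+2)$,
\[
\dim X_\tau\le(r-1)s+L(W+1)<2L(W+2)=L(s-t).
\]
Let $\mathcal V_0$ be the union of the Zariski closures of the sets $X_\tau$.

We claim that \eqref{eq:all} implies $(\jet(f_1),\dots,\jet(f_L))\in\mathcal V_0$. Let $\tau$ be the transcript of $f$, and let $\Pi$ be the product of its polynomials $G'$. Let $U$ be any polynomial over $\K$ that vanishes on $X_\tau$. By the Nullstellensatz, a power of $\Pi U$ lies in the ideal generated by the polynomials $\mathcal D^cG$. Each of these vanishes at $f$, while $\Pi(f)\ne0$. As $\K[[T]]$ is a domain, $U(f)=0$. Setting $T=0$ shows that $U$ vanishes at the tuple of jets, which proves the claim. Note that we did not need $\Pi(f)$ to be nonzero at $T=0$.

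Finally, suppose that $u_1,\dots,u_L$ are distinct messages and that all $f_{u_i}$ are close to the same input lists. By Theorem~\ref{thm:univ}, their expansions at $\alpha$ satisfy \eqref{eq:all}. Their jets $(u_i,\psi(u_i))$ thus form a point of $\mathcal V_0$, so $\psi$ does not avoid $\mathcal V_0$.
\end{proof}

\section{Polynomial-Time List Recovery}\label{sec:alg}

Put $\Delta=(2D)^s$. Let $H$ be the least positive integer with
\begin{equation}\label{eq:H}
\binom{H+W+2}{W+2}>\binom{H\Delta+W+1}{W+1}.
\end{equation}
It exists because the left side has larger degree in $H$.

A \emph{system} $\mathcal R$ assigns to every set $J\subseteq\{0,\dots,s-1\}$ of size $W+2$ a nonzero polynomial $R_J$ over $\K$, of degree at most $H$, in the coordinates of $\K^s$ indexed by $J$. Let $V(\mathcal R)\subseteq\K^s$ be the common zero set. On each of its irreducible components, any $W+2$ coordinates are algebraically dependent. Hence $\dim V(\mathcal R)\le W+1$.

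Let $L'=\binom s{W+2}\binom{H+W+2}{W+2}$ be the number of coefficients in a system. Let $\mathcal V_1\subseteq(\K^s)^{L'}$ be the set of tuples whose entries all lie in $V(\mathcal R)$ for one system $\mathcal R$. This set is constructible, and
\begin{equation}\label{eq:V1}
\dim\mathcal V_1\le L'+L'(W+1)<L'(s-t).
\end{equation}
If $\psi$ avoids $\mathcal V_1$, then its graph has fewer than $L'$ points on every $V(\mathcal R)$.

\begin{theorem}\label{thm:alg}
If $\psi$ avoids $\mathcal V_1$, then Algorithm~\ref{alg} outputs exactly the messages $u$ for which $f_u$ is close to the input lists. It is deterministic and takes time $O_*(n^{O(1)})$.
\end{theorem}

\begin{algorithm}[ht]
\caption{List recovery for $\mathcal C_\psi$}\label{alg}
\KwIn{Lists $S_P\subseteq\F_q$ of size at most $\ell$}
Compute $Q$ as in Theorem~\ref{thm:one}\;
\ForEach{nonconstant iterated partial derivative $G$ of $Q$}{
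Compute the system $\mathcal R_G$ of Lemma~\ref{lem:elim}\;
Find all $u\in\F_{q^d}^{\,t}$ with $(u,\psi(u))\in V(\mathcal R_G)$\;
Add to the output each such $u$ for which $f_u$ is close to the lists\;
}
\end{algorithm}

\begin{lemma}\label{lem:elim}
Let $G$ be a nonconstant iterated partial derivative of $Q$. Let $Y_o$ be its variable of largest order, and put $G'=\partial G/\partial Y_o$. In time $O_*(n^{O(1)})$ one can compute a system $\mathcal R_G$ over $\F_{q^d}$ such that $\jet(f)\in V(\mathcal R_G)$ for every $f\in\RR(kP_\infty)$ with $G(f)=0$ and $G'(f)\ne0$.
\end{lemma}
\begin{proof}
Use \eqref{eq:sep} to solve for $Y_{o+1},\dots,Y_{s-1}$ in turn. This gives polynomials $A,A_0,\dots,A_{s-1}$ in $F[Y_0,\dots,Y_o]$, where $A$ is a power of $G'$, such that every $f$ in the statement satisfies
\[
f^{[j]}=A_j(f)/A(f)\qquad(j<s).
\]
Each $G_c$ has total degree at most $D$, so a step replaces the common denominator $A$ by $A^DG'$. It replaces a bound $x\ge1$ on all the degrees by $Dx+D\le2Dx$. Thus all the degrees are at most $\Delta$.

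Fix $J$ of size $W+2$. Consider the products $A^{H-|\beta|}\prod_{j\in J}A_j^{\beta_j}$ for exponent vectors $\beta$ with $|\beta|\le H$. They have degree at most $H\Delta$ in at most $W+1$ variables. By \eqref{eq:H}, they are linearly dependent over $F$. A dependence is a nonzero polynomial over $F$ of degree at most $H$ that vanishes at $(f^{[j]})_{j\in J}$ for every such $f$.

Expand its coefficients at $\alpha$, divide by $T^v$ where $v$ is their least valuation, and set $T=0$. The result is a nonzero polynomial $R_J$ over $\F_{q^d}$. Since the $f^{[j]}$ have no pole at $\alpha$, this polynomial vanishes at $\jet(f)$.

For the running time, find the dependence by Cramer's rule. Every element of $F$ that arises is then a polynomial of degree $O_*(1)$ in the coefficients of $Q$ and their derivatives of order less than $s$. By Lemma~\ref{lem:poles}, it is regular at $\alpha$ and its pole divisor has degree $O_*(n)$. So it is either zero or has valuation $O_*(n)$ at $\alpha$. The whole computation, including the zero tests, therefore takes $O_*(1)$ operations on power series over $\F_{q^d}$ truncated at precision $O_*(n)$.
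\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
If $f_u$ is close, then $Q(f_u)=0$. By Lemma~\ref{lem:sep}, one of the polynomials $G$ in the loop has $G(f_u)=0$ and $G'(f_u)\ne0$. By Lemma~\ref{lem:elim}, $(u,\psi(u))\in V(\mathcal R_G)$, so $u$ is output. The final test rejects every message that is not close.

The loop has $O_*(1)$ iterations. In each of them, $u$ is constrained by $O_*(1)$ equations of degree $O_*(1)$ in $t=O_*(1)$ variables. Since $\psi$ avoids $\mathcal V_1$, these equations have finitely many solutions in $\K^t$. Their ideal therefore contains a nonzero univariate polynomial in each coordinate.

Gr\"obner basis computations find such polynomials, of degree $O_*(1)$, with $O_*(1)$ field operations \cite{Dub90}. Berlekamp's algorithm \cite{Ber70} finds their roots in $\F_{q^d}$ in deterministic time $O_*(d^{O(1)})$, since the characteristic is fixed. We then test the $O_*(1)$ combinations of roots.
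\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sets $\mathcal V_0$ and $\mathcal V_1$ depend only on $\ell,a,\delta$. By Theorem~\ref{thm:list}, \eqref{eq:V1} and Lemma~\ref{lem:avoid}, we can find in time $O_*(1)$ a map $\psi$ that avoids both.

Section~\ref{sec:code} gives a code $\mathcal C_\psi$ with the claimed rate and distance for every large $j$, and its length is at least $p^{j+1}$. By Lemma~\ref{lem:par}(d), the alphabet has size $q\le B^5=(4\ell/a)^{O(a/\delta)}$. By Theorem~\ref{thm:list} and Lemma~\ref{lem:par}(d), the list size is less than $110\,\ell a/\delta^2$. Theorem~\ref{thm:alg} supplies the decoder.
\end{proof}

Corollary~\ref{cor:cap} follows by taking $\ell=1$ and $a=R+\delta$, because $a\ln(4/a)\le\ln4$ for $0<a\le1$.

\section{Open Problems and Future Directions}\label{sec:open}

\subsection{Optimal List Size at Every Rate}
Can the list size in Theorem~\ref{thm:main} be lowered to $O(\ell/\delta)$ with the same alphabet? The universal equation already involves only $O(\ell/\delta)$ functions. The extra factor $a/\delta$ appears because $\psi$ may use only a $\delta/a$ fraction of the jet as redundancy. Removing it seems to require more information about $\mathcal V_0$ than its dimension.

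\subsection{Faster Decoding}
It remains open to combine rate $\Omega(\eps)$, alphabet size $\poly(1/\eps)$ and linear-time decoding in an explicit code. This is so even for unique decoding, where \cite{LM24} needs a randomized construction to get a polynomial alphabet.

\subsection{Smaller Alphabets and Linear Codes}
We did not optimize the exponent of the alphabet size, and it is far larger than the one in Proposition~\ref{prop:lower}. We also do not know whether Theorem~\ref{thm:high} can be achieved by an explicit additive code. For list recovery close to capacity with large $\ell$, nonlinearity is unavoidable \cite{LS25}.

\begin{thebibliography}{BCPZ26}
\small
\bibitem[BCC+26]{BCC26} J. Brakensiek, Y. Chen, M. Cheraghchi, R. Goyal, V. Guruswami, A. Putterman, and Z. Zhang. Explicit subspace evasive sets via subspace designs. arXiv:2611.14909, 2026.
\bibitem[BCP+26]{BCP26} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, and K. Z. Zheng. Algorithmic list decoding of Reed--Solomon codes up to capacity. arXiv:2609.08005, 2026.
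\bibitem[BCPZ26]{BCPZ26} J. Brakensiek, Y. Chen, A. Putterman, and Z. Zhang. Bounds and limitations on codes achieving list recovery capacity. arXiv:2607.19576, 2026.
\bibitem[Ber70]{Ber70} E. Berlekamp. Factoring polynomials over large finite fields. \emph{Math. Comp.}, 24, 1970.
\bibitem[Buk15]{Buk15} B. Bukh. Random algebraic construction of extremal graphs. \emph{Bull. London Math. Soc.}, 47, 2015.
\bibitem[CZ25]{CZ25} Y. Chen and Z. Zhang. Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. In \emph{STOC}, 2025.
\bibitem[DKL14]{DKL14} Z. Dvir, J. Koll\'ar, and S. Lovett. Variety evasive sets. \emph{Comput. Complexity}, 23, 2014.
\bibitem[DL12]{DL12} Z. Dvir and S. Lovett. Subspace evasive sets. In \emph{STOC}, 2012.
\bibitem[Dub90]{Dub90} T. Dub\'e. The structure of polynomial ideals and Gr\"obner bases. \emph{SIAM J. Comput.}, 19, 1990.
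\bibitem[GG80]{GG80} M. Green and P. Griffiths. Two applications of algebraic geometry to entire holomorphic mappings. In \emph{The Chern Symposium 1979}. Springer, 1980.
\bibitem[GGH26]{GGH26} R. Goyal, V. Guruswami, and J.-T. Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218, 2026.
\bibitem[GI01]{GI01} V. Guruswami and P. Indyk. Expander-based constructions of efficiently decodable codes. In \emph{FOCS}, 2001.
\bibitem[GP08]{GP08} V. Guruswami and A. Patthak. Correlated algebraic-geometric codes: improved list decoding over bounded alphabets. \emph{Math. Comp.}, 77, 2008.
\bibitem[GR08]{GR08} V. Guruswami and A. Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. \emph{IEEE Trans. Inform. Theory}, 54, 2008.
\bibitem[GRZ22]{GRZ22} Z. Guo and N. Ron-Zewi. Efficient list-decoding with constant alphabet and list sizes. \emph{IEEE Trans. Inform. Theory}, 68, 2022.
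\bibitem[GS96]{GS96} A. Garcia and H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. \emph{J. Number Theory}, 61, 1996.
\bibitem[Gur04]{Gur04} V. Guruswami. Better extractors for better codes? In \emph{STOC}, 2004.
\bibitem[Gur11]{Gur11} V. Guruswami. Linear-algebraic list decoding of folded Reed--Solomon codes. In \emph{CCC}, 2011.
\bibitem[GX22]{GX22} V. Guruswami and C. Xing. Optimal rate list decoding over bounded alphabets using algebraic-geometric codes. \emph{J. ACM}, 69, 2022.
\bibitem[HKS26]{HKS26} P. Harsha, M. Kumar, and R. Saptharishi. Reed--Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610, 2026.
\bibitem[Jer26]{Jer26} F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes. arXiv:2609.05870, 2026.
\bibitem[JMST25]{JMST25} F. G. Jeronimo, T. Mittal, S. Srivastava, and M. Tulsiani. Explicit codes approaching generalized Singleton bounds. In \emph{STOC}, 2025. arXiv:2502.07308.
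\bibitem[Kop15]{Kop15} S. Kopparty. List-decoding multiplicity codes. \emph{Theory Comput.}, 11, 2015.
\bibitem[Liu26]{Liu26} S. Liu. Efficient construction of subspace design codes over constant alphabet. arXiv:2610.19691, 2026.
\bibitem[LM24]{LM24} X. Li and S. Mao. Improved explicit near-optimal codes in the high-noise regimes. arXiv:2410.15506, 2024.
\bibitem[LS25]{LS25} R. Li and N. Shagrithaya. Near-optimal list-recovery of linear code families. In \emph{RANDOM}, 2025.
\bibitem[PV05]{PV05} F. Parvaresh and A. Vardy. Correcting errors beyond the Guruswami--Sudan radius in polynomial time. In \emph{FOCS}, 2005.
\bibitem[SAK+01]{SAK01} K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, and V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound. \emph{IEEE Trans. Inform. Theory}, 47, 2001.
\bibitem[Sho90]{Sho90} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 54, 1990.
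\bibitem[ST25]{ST25} S. Srivastava and M. Tulsiani. List decoding expander-based codes up to capacity in near-linear time. arXiv:2504.20333, 2025.
\bibitem[Sti09]{Sti09} H. Stichtenoth. \emph{Algebraic Function Fields and Codes}. Springer, 2nd edition, 2009.
\bibitem[SuT23]{SuT23} B. Sudakov and I. Tomon. Evasive sets, covering by subspaces, and point-hyperplane incidences. \emph{Discrete Comput. Geom.}, 2023.
\end{thebibliography}

\end{document}
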